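\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{\underline{Theorem}}[section]
\newtheorem{lemma}{\underline{Lemma}}[section]
\newtheorem{example}{\underline{Example}}[section]
\newtheorem{remark}{\underline{Remark}}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,{\rm d}}

\begin{document}
\title{Optimal Online Policies for Energy Harvesting Transmission and Speed Scaling with Non-Ideal Circuit Power}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The off-line scheduling of a transmitter with non-ideal circuit power is well understood, both when harvested energy is to be turned into throughput and when packets with deadlines are to be delivered with the least energy. This paper studies the loss incurred when the arrivals are arbitrary and are revealed only causally. We give one \emph{online} policy for both problems, together with matching converse results. First, when rate $x>0$ requires power $x^\nu+\alpha$ with $\nu>1$ and $\alpha\ge0$, we prove that the optimal competitive ratio for energy is exactly $\Gamma(\nu)=\nu^{-1}(e^z/z)^{\nu-1}$, where $z>0$ solves $(\nu-1)z=\nu(1-e^{-(\nu-1)z})$. The case $\alpha=0$ settles the online \emph{speed scaling} problem posed by Yao, Demers and Shenker in 1995. In particular, $\Gamma(2)\approx1.5441$ and $\Gamma(3)\approx2.8141$, whereas the best earlier guarantees known to us are 2.4 and 6.7. Next, we show that the same formula with $0<\nu<1$ gives the largest fraction of the off-line throughput that an energy harvesting transmitter with rate function $P^\nu$ and an ideal circuit can guarantee. Finally, for \emph{every} concave rate function and \emph{every} circuit power, we show that an online transmitter with $e$ times the bandwidth does at least as well as the off-line optimum on every arrival sequence. The factor $e$ cannot be lowered.
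\end{abstract}

\begin{IEEEkeywords}
Energy harvesting, circuit power, online power control, speed scaling, competitive ratio.
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}

\IEEEPARstart{E}{nergy} efficient transmission rests on a simple principle. Since the rate is a concave function of the transmit power, a transmitter should spread its activity as evenly over time as its constraints allow. Non-ideal circuit power adds one qualification. Below the power that maximizes the \emph{energy efficiency} (EE), it is better to alternate between that power and sleep \cite{Miao}.

Two scheduling problems are built on this principle. In the first, \emph{energy} arrives over time and the throughput is to be maximized. Its off-line solution is a staircase power allocation \cite{Yang,Ho}. Xu and Zhang \cite{Xu} showed that circuit power turns the staircase into a two-phase policy, which first maximizes the EE and then the \emph{spectrum efficiency} (SE). In the second problem, \emph{data} arrives with deadlines and the energy is to be minimized \cite{Uysal,Zafer}. For processors this problem is known as \emph{speed scaling}. Its off-line solution is due to Yao, Demers and Shenker \cite{YDS}, and the counterpart of the EE-maximizing power is the critical speed of \cite{Irani}.

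All of these solutions need the future arrivals. For causal operation, \cite{Xu} proposed a heuristic and observed in simulations that it comes close to the off-line optimum. Later work obtained guarantees for independent and identically distributed energy arrivals (see \cite{Shaviv} and the monograph \cite{YangChen}), while \cite{Vaze} showed that no constant competitive ratio is possible if both the energy and the fading are arbitrary. A basic question remains for the constant channel of \cite{Xu}: with no statistical model at all, how much is knowledge of the future worth, and which online policy loses the least?

This question has been studied most intensively for speed scaling with power $x^\nu$ at speed $x$. The Average Rate policy is $2^{\nu-1}\nu^\nu$-competitive \cite{YDS}. Bansal, Kimbrel and Pruhs \cite{BKP} proved that the Optimal Available policy is $\nu^\nu$-competitive, and gave a policy with ratio $2(\nu/(\nu-1))^\nu e^\nu$. They also showed that $e$ is the optimal ratio for the peak speed. Bansal, Chan, Katz and Pruhs \cite{BCKP} obtained the ratios 2.4 for $\nu=2$ and 6.7 for $\nu=3$, and the lower bound $e^{\nu-1}/\nu$ for deterministic policies. To our knowledge, the optimal ratio has not been determined for any $\nu>1$, and even its order of growth in $\nu$ was unknown.

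In this paper, we treat the two problems together. The main results are as follows.
\begin{itemize}
\item We propose a \emph{layered} online policy with a single parameter. One inequality bounds its performance for all convex costs simultaneously, and hence for all rate functions and circuit powers.
\item We prove that this policy is exactly optimal for power laws, even among randomized policies. This determines the competitive ratio of speed scaling for every $\nu>1$, with or without circuit power. It also determines the competitive ratio of energy harvesting transmission with rate function $P^\nu$, $0<\nu<1$, and an ideal circuit.
\item For an arbitrary rate function and circuit power, we show that $e$ times the bandwidth fully replaces knowledge of the future, and that no smaller factor does so in general. With no extra bandwidth, the policy attains at least $71.7\%$ of the off-line throughput of \cite{Xu} on every energy arrival sequence.
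\end{itemize}

Several ingredients have precedents. The monotonicity in Lemma \ref{lem:levels} is of the kind familiar from parametric maximum flow \cite{GGT}. Spreading a load with density proportional to $1/\theta$ was used by Bar-Noy, Freund and Naor \cite{BFN} for hierarchical servers; we apply it to rate levels. Our converse uses a martingale that is stopped when it falls to a fixed fraction of its record value, in the spirit of Az\'ema and Yor \cite{AY}. The converse for the factor $e$ adapts the peak-speed lower bound of \cite{BKP}.

Section \ref{sec:model} formulates the two problems. Section \ref{sec:offline} collects the required off-line facts, and Section \ref{sec:online} presents the online policy. Section \ref{sec:opt} establishes its optimality, Section \ref{sec:num} gives numerical values, and Section \ref{sec:conc} concludes.

\section{System Model and Problem Formulation}\label{sec:model}

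We use the transmitter model of \cite{Xu}. Transmit power $P$ yields the rate $R(P)$, where $R$ is continuous, increasing and strictly concave with $R(0)=0$. An example is the Shannon rate
\begin{equation}\label{eq:shannon}
R(P)=W\log_2\Big(1+\frac{P}{N_0W}\Big).
\end{equation}
The transmitter consumes $P+\alpha$ when it is on and nothing when it is off, where $\alpha\ge0$ is the circuit power. Parallel channels with a common circuit power reduce to this model by the nested optimization in \cite{Xu}.

Time sharing between the on and off modes is allowed, and is realized to any accuracy by switching within short frames. An average consumed power $x$ then yields the rate $\bar R(x)$, where $\bar R$ is the least concave majorant of $R((x-\alpha)^+)$. For $\alpha>0$, it is linear up to $P_{ee}+\alpha$, where $P_{ee}$ maximizes $R(P)/(P+\alpha)$, and it equals $R(x-\alpha)$ afterwards. Likewise, for unbounded $R$, an average rate $x$ costs the power $\bar\Phi(x)$, where $\bar\Phi$ is the greatest convex minorant of
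\begin{equation}\label{eq:phi}
\Phi(x)=\begin{cases}R^{-1}(x)+\alpha,&x>0,\\0,&x=0.\end{cases}
\end{equation}

A transmitter with \emph{$c$ times the bandwidth} has the functions $c\bar R(x/c)$ and $c\bar\Phi(x/c)$ instead. For (\ref{eq:shannon}), this replaces $W$ by $cW$ and also charges the larger circuit power $c\alpha$. It receives no additional energy.

There are $N$ arrivals within the horizon $(0,T]$. Arrival $j$ has size $w_j>0$ and window $I_j=(r_j,d_j]$, with $0\le r_1\le\cdots\le r_N$. A \emph{schedule} is a bounded measurable function $s\ge0$. It is \emph{feasible} if $s=\sum_js_j$, where $s_j\ge0$ vanishes outside $I_j$ and $\int s_j=w_j$. Integrals without limits are over the horizon. We consider the following two problems.
\begin{itemize}
\item \textbf{(P1) Throughput maximization.} The $w_j$'s are amounts of harvested energy, the battery is unlimited, and $d_j=T$ for all $j$. The schedule is the consumed power, and $\int\bar R(s)$ is to be maximized. A policy may leave energy unused. This is the problem of \cite{Xu}.
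\item \textbf{(P2) Energy minimization.} The $w_j$'s are packet sizes and the deadlines $d_j$ are arbitrary. The schedule is the rate, and $\int\bar\Phi(s)$ is to be minimized over feasible $s$. For $\Phi(x)=x^\nu$, this is the problem of \cite{YDS}.
\end{itemize}

A policy is \emph{online} if $s(t)$ depends only on the arrivals with $r_j\le t$, and possibly on private randomness. It learns $(w_j,d_j)$ at time $r_j$ and does not know $N$. Its \emph{competitive ratio} is the worst case, over all arrival sequences, of its expected objective value divided by the off-line optimum. The ratio is thus at most one in (P1) and at least one in (P2).

\section{Off-Line Optimization}\label{sec:offline}

In this section, we describe the off-line problem one level at a time. Let $[j]=\{1,\ldots,j\}$, and let $|U|$ denote Lebesgue measure. For $S\subseteq[N]$ and $\theta\ge0$, define
\begin{equation}\label{eq:F}
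F(S,\theta)=\min_U\Big\{\theta|U|+\sum_{j\in S:\,I_j\not\subseteq U}w_j\Big\},
\end{equation}
where $U$ ranges over finite unions of intervals, including the empty set. Replacing $U$ by the union of the windows it contains cannot increase the objective, so the minimum is attained in a finite family. Put
\begin{equation}\label{eq:a}
a_j(\theta)=F([j],\theta)-F([j-1],\theta).
\end{equation}
One may think of $a_j(\theta)$ as the part of arrival $j$ that still fits under the peak limit $\theta$ once the earlier arrivals have been admitted. The whole function $a_j$ is known at time $r_j$.

\begin{lemma}\label{lem:levels}
The functions in (\ref{eq:a}) have the following properties.
\begin{enumerate}
\item Each $a_j$ is piecewise linear, continuous and non-decreasing, with $a_j(0)=0$ and $a_j(\theta)=w_j$ for large $\theta$.
\item For every interval $I$, $\sum_{j:I_j\subseteq I}a_j(\theta)\le\theta|I|$.
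\item For every feasible $f$, $\sum_j(w_j-a_j(\theta))\le\int(f-\theta)^+$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:levels}.
\end{IEEEproof}

For the converse results, we also need the staircase schedule of \cite{Yang,Ho} in the following form.

\begin{lemma}\label{lem:stair}
If $d_j=T$ for all $j$, there is a feasible $f$ such that, for every $\theta\ge0$,
\begin{equation}\label{eq:stair}
\int(f-\theta)^+\le\max_i\Big(\sum_{j\ge i}w_j-\theta(T-r_i)\Big)^+.
\end{equation}
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:levels}.
\end{IEEEproof}

\section{Online Algorithm}\label{sec:online}

For any single level $\theta$, the amounts $a_j(\theta)$ can be served online at speed $\theta$. The difficulty is to do well at all levels at once. To this end, we split the transmitter into a continuum of thin virtual servers, called \emph{layers}, and spread each arrival over them. The policy has a parameter $z>0$ and is given in Table \ref{tab:alg}.

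\begin{table}[!ht]
\renewcommand{\arraystretch}{1.3}
\caption{Layered Online Policy with Parameter $z>0$}
\label{tab:alg}\centering
\begin{tabular}{|p{3.2in}|}
\hline
\textbf{Algorithm}\\
\hline
1) At time $r_j$, compute $a_j$ from (\ref{eq:a}). To each layer $\theta>0$, give a job with window $I_j$ and size
\[ m_j(\theta)=\frac{a_j(\theta)-a_j(\theta e^{-z})}{z\theta}. \]
2) Each layer serves its own jobs at speed $1/z$, earliest deadline first (EDF), and idles only when it has none.\\
3) At time $t$, use the schedule
\[ s(t)=\frac1z\,\big|\{\theta>0:\text{layer $\theta$ is busy at time $t$}\}\big|. \]
4) If $\alpha>0$ and $s(t)$ is below the EE-maximizing level, realize it by on-off transmission at that level.\\
\hline
\end{tabular}
\end{table}

\begin{theorem}\label{thm:master}
The schedule $s$ in Table \ref{tab:alg} is online and feasible. Let $b_v=e^v/z$. For every feasible $f$, and every continuous convex $\Psi:[0,\infty)\to\mathbb R$ with $\Psi(0)=0$,
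\begin{equation}\label{eq:master}
\int\Psi(s(t))\dd t\le\frac1z\int_0^z\!\!\int\frac{\Psi(b_vf(t))}{b_v}\dd t\dd v.
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:master}.
\end{IEEEproof}

The right-hand side of (\ref{eq:master}) is an average cost of the off-line schedule, run $b_v$ times as fast for $1/b_v$ of the time. For fixed $z$, the schedule $s$ does not depend on $\Psi$. The choices $\Psi=-\bar R$ and $\Psi=\bar\Phi$ therefore cover (P1) and (P2) for all rate functions and circuit powers.

\begin{remark}
The layers need not be simulated one by one. Layer $\theta$ has a backlog at time $t$ if and only if, for some arrival time $r\le t$,
\begin{equation}\label{eq:busy}
\sum_{j:\,r\le r_j\le t}\big(a_j(\theta)-a_j(\theta e^{-z})\big)>\theta(t-r).
\end{equation}
Thus $s(t)$ is found by comparing piecewise linear functions of $\theta$. In (P2), the packets can then be sent in EDF order at rate $s(t)$.
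\end{remark}

\begin{example}\label{ex:one}
Consider one arrival of unit size with window $(0,1]$, for which the constant schedule is off-line optimal. Here $a_1(\theta)=\min(\theta,1)$. The policy uses $s(t)=1/(z(t+e^{-z}))$ until time $1-e^{-z}$ and then sleeps, leaving the end of the window free for arrivals that may still come. For $\nu>0$, $\nu\ne1$, we have $\int s^\nu=G_\nu(z)$, where
\begin{equation}\label{eq:G}
G_\nu(z)=\frac{e^{(\nu-1)z}-1}{(\nu-1)z^\nu}=\frac1z\int_0^zb_v^{\nu-1}\dd v.
\end{equation}
By Jensen's inequality, $G_\nu(z)\ge1$ when $\nu>1$.
\end{example}

\section{Optimality of the Online Algorithm}\label{sec:opt}

\subsection{Power-Law Case}

For $\nu>0$, $\nu\ne1$, let $z_\nu$ be the positive solution of
\begin{equation}\label{eq:z}
z=g_\nu(z),\qquad g_\nu(z)=\frac{\nu\,(1-e^{-(\nu-1)z})}{\nu-1}.
\end{equation}
We have $g_\nu(0)=0$ and $g_\nu'(0)=\nu$. The function $g_\nu$ is strictly concave and bounded if $\nu>1$, and strictly convex and superlinear if $\nu<1$. Hence $z_\nu$ exists and is unique, and $z-g_\nu(z)$ changes sign there. Define
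\begin{equation}\label{eq:Gamma}
\Gamma(\nu)=\frac1\nu\Big(\frac{e^{z_\nu}}{z_\nu}\Big)^{\nu-1}=G_\nu(z_\nu),
\end{equation}
where the second equality follows from (\ref{eq:z}).

\begin{theorem}\label{thm:exact}
The optimal competitive ratio over all deterministic or randomized online policies is exactly $\Gamma(\nu)$ in each of the following cases:
\begin{enumerate}
\item (P2) with $R^{-1}(x)=x^\nu$, $\nu>1$, and any $\alpha\ge0$;
\item (P1) with $R(P)=P^\nu$, $0<\nu<1$, and $\alpha=0$.
\end{enumerate}
It is attained by the deterministic policy in Table \ref{tab:alg} with $z=z_\nu$. In case 1), the converse holds even if all packets have the same deadline.
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:exact}.
\end{IEEEproof}

It may be surprising that an optimal policy slows down and even sleeps, as in Example \ref{ex:one}. The converse explains this through a random arrival sequence with two kinds of steps.
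\begin{itemize}
\item \emph{Bursts}: An arrival raises a reference schedule $\sigma$, a discrete version of the layered policy, to a new record level.
\item \emph{Waits}: Nothing arrives, and $\sigma$ descends as its upper layers become empty. After each step, a new burst occurs with the probability that makes $\sigma^{\nu-1}$ a martingale.
\end{itemize}
Since $\sigma^{\nu-1}$ is proportional to the marginal cost, no online policy gains on average by moving work earlier or later. Equation (\ref{eq:z}) is precisely the condition under which all bursts contribute expected costs of the same order, so that the beginning and the end of the sequence become negligible.

\subsection{General Rate Function and Circuit Power}

\begin{theorem}\label{thm:band}
The following statements hold.
\begin{enumerate}
\item With $e$ times the bandwidth and $z=1$, the policy in Table \ref{tab:alg} is at least as good as the off-line optimum for the original bandwidth. This holds in (P1) and (P2), for every $R$, every $\alpha\ge0$ and every arrival sequence.
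\item Let $0<c<e$. In (P2) with the Shannon rate (\ref{eq:shannon}) and any $\alpha\ge0$, every online policy with $c$ times the bandwidth has an unbounded competitive ratio. In (P1), there is a rate function for which every such policy falls short of the off-line optimum on some arrival sequence.
\item With no extra bandwidth and $z=1.7$, the policy has a competitive ratio above $0.717$ in (P1), for every $R$ and every $\alpha\ge0$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:band}.
\end{IEEEproof}

For packet transmission at the Shannon rate, the transition at $e$ is thus abrupt. Any smaller bandwidth factor can cost arbitrarily many times the off-line energy, whereas the factor $e$ costs no extra energy at all.

\section{Numerical Results}\label{sec:num}

Table \ref{tab:num} evaluates (\ref{eq:Gamma}) and compares it with the earlier bounds for speed scaling. As $\nu\to\infty$, $z_\nu$ differs from $\nu/(\nu-1)$ by an exponentially small amount, so that
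\[
\Gamma(\nu)=\big(1+O(1/\nu)\big)\,e^{\nu-1}/\nu .
\]
The lower bound of \cite{BCKP} is therefore asymptotically tight. For energy harvesting with $R(P)=\sqrt P$, we obtain $z_{1/2}\approx2.5129$ and $\Gamma(1/2)\approx0.9025$. In that case a perfect forecast is worth less than $10\%$ of the off-line throughput, however the energy arrives.

\begin{table}[!ht]
\renewcommand{\arraystretch}{1.3}
\caption{Competitive Ratio of Online Speed Scaling}
\label{tab:num}\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & $\nu=2$ & $\nu=3$ & $\nu\to\infty$\\
\hline
Lower bound \cite{BCKP} & 1.359 & 2.463 & $e^{\nu-1}/\nu$\\
Upper bound \cite{BKP,BCKP} & 2.4 & 6.7 & $\sim2e^{\nu+1}$\\
Optimal ratio $\Gamma(\nu)$ & 1.5441 & 2.8141 & $\sim e^{\nu-1}/\nu$\\
Parameter $z_\nu$ & 1.5936 & 1.4107 & $\to1$\\
\hline
\end{tabular}
\end{table}

\section{Concluding Remarks}\label{sec:conc}

We have given one online policy for throughput maximization with harvested energy and for energy minimization with deadlines. It attains the exact optimal competitive ratio for power laws, and the optimal bandwidth factor $e$ over all rate functions and circuit powers.

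Some questions are not settled here. For (P1) with the Shannon rate and a given circuit power, Theorem \ref{thm:band} provides guarantees but does not identify the optimal ratio or the smallest sufficient bandwidth factor. Finite batteries, fading and an energy cost for waking up are outside our model.

\appendices

\section{Proofs of Lemmas \ref{lem:levels} and \ref{lem:stair}}\label{app:levels}

We first show that, for $\theta\le\theta'$ and $S,S'\subseteq[N]$,
\begin{equation}\label{eq:exch}
F(S\cup S',\theta)+F(S\cap S',\theta')\le F(S,\theta')+F(S',\theta).
\end{equation}
Let $U$ and $U'$ attain the first and second minima on the right. Use $U\cup U'$ and $U\cap U'$ for the first and second terms on the left. Then
\begin{align*}
\theta|U\cup U'|+\theta'|U\cap U'|&=\theta|U|+\theta|U'|+(\theta'-\theta)|U\cap U'|\\
&\le\theta'|U|+\theta|U'|.
\end{align*}
For $j\in S\cap S'$, the window $I_j$ is contained in at least as many of $U\cup U'$, $U\cap U'$ as of $U$, $U'$. An index in only one of $S,S'$ appears on the left only in the first term, and is charged there only if it is charged on the right. This proves (\ref{eq:exch}).

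Each $F(S,\cdot)$ is a minimum of finitely many affine functions. It vanishes at zero and equals $\sum_{j\in S}w_j$ for large $\theta$. Taking $S=[j]$ and $S'=[j-1]$ in (\ref{eq:exch}) gives $a_j(\theta)\le a_j(\theta')$. Part 1) follows.

For part 2), let $J=\{j:I_j\subseteq I\}$. For $j\in J$, take $\theta'=\theta$, $S=[j-1]$ and $S'=J\cap[j]$ in (\ref{eq:exch}). This gives
\[
a_j(\theta)\le F(J\cap[j],\theta)-F(J\cap[j-1],\theta).
\]
Summing over $j\in J$ yields $\sum_{j\in J}a_j(\theta)\le F(J,\theta)\le\theta|I|$.

For part 3), let $U$ attain $F([N],\theta)=\sum_ja_j(\theta)$. Then
\[
\int(f-\theta)^+\ge\sum_{j:I_j\subseteq U}w_j-\theta|U|=\sum_jw_j-F([N],\theta).
\]
This proves Lemma \ref{lem:levels}.

For Lemma \ref{lem:stair}, let $A(t)=\sum_{r_j<t}w_j$, and let $f$ be the slope of the greatest convex minorant of $A$ on $[0,T]$. The minorant is piecewise linear, and it agrees with $A$ at $0$, at $T$ and at its breakpoints, which are arrival times. Serving the arrivals in order shows that $f$ is feasible. The set $\{f>\theta\}$ is either empty or, up to a null set, of the form $(r,T]$, where $r$ is an arrival time at which the minorant touches $A$. In the latter case $\int(f-\theta)^+=A(T)-A(r)-\theta(T-r)$, which gives (\ref{eq:stair}).

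\section{Proof of Theorem \ref{thm:master}}\label{app:master}

The policy is online because $m_j$ is known at time $r_j$. By Lemma \ref{lem:levels}, $m_j\ge0$, and for every interval $I$,
\[
\sum_{j:I_j\subseteq I}m_j(\theta)\le\frac1{z\theta}\sum_{j:I_j\subseteq I}a_j(\theta)\le\frac{|I|}{z}.
\]
Preemptive EDF at a constant speed meets all deadlines whenever, for every interval, the total size of the jobs with windows inside it is at most the speed times its length \cite{Horn}. Hence every layer completes each of its jobs within its window.

Let $o_j=w_j-a_j$, which vanishes for large arguments. For $\theta_0>0$,
\begin{align}
\int_{\theta_0}^\infty m_j(\theta)\dd\theta
&=\frac1z\int_{\theta_0}^\infty\big(o_j(\theta e^{-z})-o_j(\theta)\big)\frac{{\rm d}\theta}{\theta}\nonumber\\
&=\frac1z\int_0^zo_j(\theta_0e^{-v})\dd v.\label{eq:tail}
\end{align}
Letting $\theta_0\to0$ gives $\int_0^\infty m_j(\theta)\dd\theta=w_j$. Define $s_j(t)$ as $1/z$ times the measure of the set of layers that serve job $j$ at time $t$. Then $s=\sum_js_j$ and $\int s_j=w_j$. Also, $s$ is bounded because $m_j(\theta)=0$ for large $\theta$. Thus $s$ is feasible.

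Fix $\lambda>0$ and put $\theta_0=z\lambda$. The layers $\theta\le\theta_0$ contribute at most $\lambda$ to $s(t)$. Hence $\int(s-\lambda)^+$ is at most the total work given to the layers above $\theta_0$. By (\ref{eq:tail}), part 3) of Lemma \ref{lem:levels} and $\theta_0e^{-v}=\lambda/b_v$,
\[
\int(s-\lambda)^+\le\frac1z\int_0^z\!\!\int(f-\lambda/b_v)^+\dd t\dd v.
\]
This is (\ref{eq:master}) for $\Psi(x)=(x-\lambda)^+$. For linear $\Psi$, (\ref{eq:master}) holds with equality, since $\int s=\int f$.

If the right derivative $\Psi'(0)$ is finite, then
\[
\Psi(x)=\Psi'(0)x+\int_{(0,\infty)}(x-\lambda)^+\mu({\rm d}\lambda)
\]
for a non-negative measure $\mu$, and (\ref{eq:master}) follows by integration. Otherwise, apply this case to $\Psi(x+\epsilon)-\Psi(\epsilon)$, which converges to $\Psi(x)$ uniformly on bounded sets as $\epsilon\to0$.

\section{Proof of Theorem \ref{thm:exact}}\label{app:exact}

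\subsection{Achievability}

Let $z=z_\nu$. If $\alpha=0$, apply Theorem \ref{thm:master} to $\Psi(x)=x^\nu$ for $\nu>1$, and to $\Psi(x)=-x^\nu$ for $\nu<1$. By (\ref{eq:G}), the ratio $G_\nu(z)=\Gamma(\nu)$ is achieved.

Now let $\nu>1$ and $\alpha>0$, and define the convex function
\[
H(x)=\frac1z\int_0^z\frac{\bar\Phi(b_vx)}{b_v}\dd v.
\]
We have $H(0)=0$. Since $\bar\Phi(x)\le x^\nu+\alpha$ and $\Gamma(\nu)\ge1$, for $x>0$,
\[
H(x)\le\Gamma(\nu)x^\nu+(1-e^{-z})\alpha\le\Gamma(\nu)\Phi(x).
\]
Thus $H/\Gamma(\nu)$ is a convex minorant of $\Phi$, and so $H\le\Gamma(\nu)\bar\Phi$. Theorem \ref{thm:master} gives $\int\bar\Phi(s)\le\Gamma(\nu)\int\bar\Phi(f)$ for every feasible $f$.

\subsection{A Random Arrival Sequence}

For the converse, first let $\alpha=0$. We treat $\nu>1$ and $\nu<1$ together. For an integer $n\ge1$, a number $\rho>1$ and $\beta\in\{1,\nu\}$, put
\[
\kappa_\beta=(1-\rho^{-\beta})\sum_{i=0}^n\rho^{-i(\beta-1)}.
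\]
If $\rho=e^{z/(n+1)}$ and $n\to\infty$, then $\kappa_1\to z$ and $\kappa_\nu\to g_\nu(z)$. Since $z-g_\nu(z)$ changes sign at $z_\nu$, the intermediate value theorem provides, for all large $n$, a value $\rho=\rho_n$ such that
\begin{equation}\label{eq:crit}
\kappa_1=\kappa_\nu=:\kappa,
\end{equation}
with $\kappa\to z_\nu$ and $\rho^n\to e^{z_\nu}$ as $n\to\infty$. Fix such a pair $(n,\rho)$ and an integer $K\ge1$. Below, $C_1,C_2,\ldots$ are positive constants that depend on $n,\rho,\nu$ but not on $K$.

Let $u_j=\rho^j$ for $j\in\mathbb Z$. All deadlines equal $T=1$, and $x=1-t$ denotes the remaining time. The construction maintains an integer \emph{level} $\ell$ and continuous auxiliary variables $q_j(t)$, $j\in\mathbb Z$. Initially, $q_j=1$ for $j<0$ and $q_j=0$ for $j\ge0$. Time is divided into steps, and the first step is burst $0$.
\begin{itemize}
\item \emph{Burst $k$}, $0\le k<K$. The level is $\ell=k+n$. The duration is $\tau_k=(x-q_k)/\rho^n$, evaluated at the start $r_k$ of the step. At time $r_k$ there is one arrival, of size $w_k=u_{k+n}\tau_k$. During the step,
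\[
q_j'=\begin{cases}-1,&j<k,\\u_{k+n}/u_j-1,&k\le j\le k+n,\\0,&j>k+n.\end{cases}
\]
At its end, $q_k=x$ by the choice of $\tau_k$.
\item \emph{Wait at level $\ell$}. Nothing arrives. We have $q_j'=-1$ for $j\le\ell$ and $q_j'=0$ for $j>\ell$. The step ends when $q_\ell=0$.
\end{itemize}

Suppose that burst $k$ is the latest burst, and that a step at level $\ell$ with $k<\ell\le k+n$ has just ended. A coin is tossed. The next step is either burst $k+1$, at level $k+n+1$, or a wait at level $\ell-1$. The probabilities are chosen so that the expected new value of $u_\ell^{\nu-1}$ equals its current value. This is possible because $\ell-1<\ell<k+n+1$.

A wait at level $k$ lasts until time $1$, because $q_k=x$, and it ends the construction. If burst $K$ is selected, nothing more arrives, and the level stays at $K+n$ until time $1$. Let $t^*$ be the time at which burst $K$ is selected, with $t^*=1$ if this never happens. The variables $q_j$ are used only up to $t^*$. There are finitely many possible outcomes.

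The following invariants hold during burst $k$ and the waits that follow it:
\begin{enumerate}
\item[(a)] $q_j=x$ for $j<k$, and $q_k\le x$, with equality once the burst has ended;
\item[(b)] $q_j=0$ for $j>\ell$, and $q_\ell=0$ at the end of each step;
\item[(c)] $u_jq_j$ is non-negative and non-increasing in $j$ for $j\ge k$.
\end{enumerate}
Indeed, (a) and (b) follow by induction from the rules; note that $q_{k+n}$ is zero at the start of burst $k$ and stays zero during it. For (c), the derivative $(u_jq_j)'$ with $k\le j\le\ell$ equals $u_{k+n}-u_j$ in a burst and $-u_j$ in a wait. Both are non-increasing in $j$, and $q_\ell\ge0$ throughout the step.

By (a) and (c), $q_j$ is non-increasing over all $j\in\mathbb Z$. Moreover, $q_{k+1}\le x/\rho$ from the end of burst $k$ until the next burst. Therefore a wait above level $k$ ends before time $1$. It also follows that $q_k\le x/\rho$ at the start of every burst $k$, so that
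\begin{equation}\label{eq:tau}
(1-\rho^{-1})\rho^{-n}(1-r_k)\le\tau_k<1-r_k.
\end{equation}

Define $\sigma(t)=u_\ell$ and the \emph{price} $p(t)=\sigma(t)^{\nu-1}$. Both are constant in each step, and the successive prices form a martingale. Let
\begin{equation}\label{eq:M}
M=\E\sum_ku_{k+n}^{\nu-1}w_k=\E\sum_ku_{k+n}^\nu\tau_k,
\end{equation}
where the sums are over the arrivals that occur.

\subsection{A Conservation Law}

We claim that
\begin{equation}\label{eq:claims}
M\ge C_1K,\qquad\E\int\sigma^\nu\le\kappa M+C_2.
\end{equation}
For $\beta\in\{1,\nu\}$, define
\[
V_\beta=\sum_j(u_j^\beta-u_{j-1}^\beta)q_j=\sum_ju_j^\beta(q_j-q_{j+1}).
\]
Both series converge, since $0\le q_j\le1$ and $q_j=0$ for $j>\ell$. In a wait, $V_\beta'=-\sigma^\beta$. In burst $k$,
\begin{equation}\label{eq:Vdot}
V_\beta'=-\sigma^\beta+(1-\rho^{-\beta})\,\sigma\sum_{j=k}^{k+n}u_j^{\beta-1}=(\kappa_\beta-1)\sigma^\beta.
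\end{equation}
By (\ref{eq:crit}), the quantity
\[
Z=pV_1-V_\nu=\sum_ju_j\big(\sigma^{\nu-1}-u_j^{\nu-1}\big)(q_j-q_{j+1})
\]
is therefore constant within each step. At a coin toss, $V_1$ and $V_\nu$ do not change, while the change of $p$ has mean zero. Hence $Z$ is a martingale up to $t^*$.

If the construction ends with a wait, then all $q_j$ vanish at time $1$, and so $Z=0$. At the moment when burst $k\le K$ is selected, the differences $q_j-q_{j+1}$ are non-negative, sum to $x$, and vanish unless $k-1\le j\le k+n-1$. Since $\sigma=u_{k+n}$, the value of $Z$ at that moment has the sign of $\nu-1$ and satisfies
\[
C_3u_k^\nu x\le|Z|\le C_4u_k^\nu x.
\]
In particular, the initial value $Z_0$ is non-zero. Let $x_k$ be the remaining time when burst $k$ is selected, with $x_k=0$ if it is never selected. Optional stopping gives
\begin{equation}\label{eq:order1}
\frac{|Z_0|}{C_4}\le\E[u_k^\nu x_k]\le\frac{|Z_0|}{C_3},\qquad0\le k\le K.
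\end{equation}

The lower bound in (\ref{eq:order1}), together with (\ref{eq:tau}) and (\ref{eq:M}), proves $M\ge C_1K$. Next, integrating $V_\nu'$ and using $V_\nu\ge0$, we obtain
\[
\E\int_0^{t^*}\sigma^\nu\dd t=\kappa M+V_\nu(0)-\E V_\nu(t^*)\le\kappa M+V_\nu(0).
\]
The time after $t^*$ contributes $\E[u_{K+n}^\nu x_K]$, which is bounded independently of $K$ by (\ref{eq:order1}). This proves (\ref{eq:claims}).

\subsection{Bound on Every Online Policy}

Let $s$ be the schedule of an online policy. The endpoints of a step, and all arrivals before its end, are determined by the preceding coin tosses. Hence the integral of $s$ over that step is determined by those tosses and by the private randomness of the policy. Let $p_\infty$ be the final price. The martingale property, applied step by step, gives
\[
\E\int ps=\E\Big[p_\infty\int s\Big],\qquad M=\E\Big[p_\infty\sum_kw_k\Big].
\]
Thus $\E\int ps=M$ in (P2), and $\E\int ps\le M$ in (P1).

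For $\nu>1$, H\"older's inequality gives
\[
M\le\Big(\E\int s^\nu\Big)^{1/\nu}\Big(\E\int\sigma^\nu\Big)^{1-1/\nu}.
\]
For $\nu<1$, write $s^\nu=(ps)^\nu(\sigma^\nu)^{1-\nu}$ and apply H\"older's inequality to this product. With (\ref{eq:claims}), we obtain
\begin{equation}\label{eq:on}
\E\int s^\nu\ \begin{cases}\ge M^\nu(\kappa M+C_2)^{1-\nu},&\nu>1,\\ \le M^\nu(\kappa M+C_2)^{1-\nu},&\nu<1.\end{cases}
\end{equation}

\subsection{Bound on the Off-Line Optimum}

Fix an outcome and an arrival $k$ that occurs in it. During any burst $i\le k$, we have $(u_kq_k)'\ge u_{i+n}-u_k$. This is an equality if $k\le i+n$, and otherwise the right-hand side is negative while $q_k'=0$. During a wait, $(u_kq_k)'\ge-u_k$. Integrate from $r_i$ to the end of burst $k$, where $q_k=x$, and use $q_k(r_i)\ge0$. This gives
\[
\sum_{j=i}^kw_j\le u_k(1-r_i),\qquad0\le i\le k.
\]
Given $\theta>0$, apply this to the last arrival $k$ with $u_k\le\theta$, if there is one. The schedule $f$ of Lemma \ref{lem:stair} then satisfies
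\begin{equation}\label{eq:offlevel}
\int(f-\theta)^+\le\sum_{k:u_k>\theta}w_k,\qquad\int\min(f,\theta)\ge\sum_{k:u_k\le\theta}w_k,
\end{equation}
where the second inequality follows from the first and $\int f=\sum_kw_k$.

Now use the identities
\[
y^\nu=\begin{cases}\nu(\nu-1)\int_0^\infty\theta^{\nu-2}(y-\theta)^+\dd\theta,&\nu>1,\\[2pt] \nu(1-\nu)\int_0^\infty\theta^{\nu-2}\min(y,\theta)\dd\theta,&\nu<1.\end{cases}
\]
With (\ref{eq:offlevel}), they show that $\int f^\nu$ is at most $\nu\sum_ku_k^{\nu-1}w_k$ if $\nu>1$, and at least this quantity if $\nu<1$. By (\ref{eq:M}),
\begin{equation}\label{eq:off}
\E\int f^\nu\ \begin{cases}\le\nu\rho^{-n(\nu-1)}M,&\nu>1,\\ \ge\nu\rho^{-n(\nu-1)}M,&\nu<1.\end{cases}
\end{equation}

\subsection{Completion of the Converse}

A competitive guarantee that holds for every arrival sequence also holds on average over our random sequence. Divide (\ref{eq:on}) by (\ref{eq:off}) and let $K\to\infty$, so that $M\to\infty$ by (\ref{eq:claims}). The competitive ratio is then at least
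\[
\frac1\nu\Big(\frac{\rho^n}{\kappa}\Big)^{\nu-1}
\]
if $\nu>1$, and at most this value if $\nu<1$. As $n\to\infty$, the value tends to $\Gamma(\nu)$.

Finally, let $\nu>1$ and $\alpha>0$, and multiply all arrival sizes by $\Lambda$. Since $\bar\Phi(y)\ge y^\nu$, the expected online cost is at least $\Lambda^\nu$ times the bound in (\ref{eq:on}). The off-line cost is at most $\Lambda^\nu\int f^\nu+\alpha$. Letting $\Lambda\to\infty$ before the other limits gives the same converse. This completes the proof of Theorem \ref{thm:exact}.

\section{Proof of Theorem \ref{thm:band}}\label{app:band}

For part 1), let $\Psi_0$ be $\bar\Phi$ or $-\bar R$. Apply Theorem \ref{thm:master} with $z=1$ to $\Psi(x)=e\Psi_0(x/e)$. Since $b_v\le e$, convexity and $\Psi_0(0)=0$ give
\[
\frac{\Psi(b_vx)}{b_v}=\frac e{b_v}\Psi_0\Big(\frac{b_v}{e}x\Big)\le\Psi_0(x).
\]
Hence $\int e\Psi_0(s/e)\le\int\Psi_0(f)$ for every feasible $f$, as required.

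For part 3), $\bar R$ is concave and non-decreasing with $\bar R(0)=0$, so $\bar R(bx)/b\ge\min(1,1/b)\bar R(x)$. For $z\ge1$, Theorem \ref{thm:master} therefore guarantees the fraction
\[
\frac1z\int_0^z\min(1,ze^{-v})\dd v=\frac{\ln z+1-ze^{-z}}{z}.
\]
At $z=1.7$, this exceeds $0.717$.

For part 2), fix $c'\in(c,e)$. Choose $\rho>1$ close to one, and then $N$ large, so that
\[
\eta:=1-\frac{c'\big((N-1)(\rho-1)+\rho\big)}{Ne\ln\rho}>0.
\]
Consider $N$ arrivals of size $\Lambda$ at the times $r_i=1-\rho^{-(i-1)}$, all with deadline $1$. Put $r_{N+1}=1$, $J_i=(r_i,r_{i+1}]$ and $y_i=\Lambda\rho^i/(e\ln\rho)$. Then
\begin{equation}\label{eq:sumJ}
\sum_{i=1}^Nc'y_i|J_i|=(1-\eta)N\Lambda.
\end{equation}

Call the sequence of the first $i$ arrivals \emph{prefix $i$}. Its last $k$ arrivals have total size $k\Lambda$, and the first of them has a window of length $\rho^{k-i}$. Since $k\rho^{-k}\le1/(e\ln\rho)$, Lemma \ref{lem:stair} shows that prefix $i$ has a feasible schedule bounded by $y_i$.

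An online policy behaves on the interior of $J_i$ in the same way for prefix $i$ as for the full sequence. By (\ref{eq:sumJ}), one of the following must hold:
\begin{enumerate}
\item[(i)] for some $i$, on prefix $i$, the expected time average of $s$ over $J_i$ exceeds $c'y_i$;
\item[(ii)] on the full sequence, the expected unserved amount is at least $\eta N\Lambda$.
\end{enumerate}

In (P2), case (ii) is infeasible. In case (i), $\bar\Phi\ge R^{-1}$ and Jensen's inequality show that the expected online energy is at least $c|J_i|R^{-1}(c'y_i/c)$. The off-line energy is at most $R^{-1}(y_i)+\alpha$. For the Shannon rate, $R^{-1}$ grows exponentially. Since $c'>c$, the quotient of the two bounds tends to infinity with $\Lambda$, for each of the $N$ values of $i$.

In (P1), take $\alpha=0$ and choose $\Lambda$ so that $c'y_N/c\le1$. For an integer $m\ge1$, let
\[
R(x)=x-D(x),\qquad D(x)=\int_0^x\frac{y^m}{1+y^m}\dd y.
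\]
This $R$ is increasing and strictly concave, and $D$ is convex. Call the harvested energy minus the throughput the \emph{loss}. The off-line loss on prefix $i$ is at most $y_i^{m+1}/(m+1)$. The online loss is the unused energy plus $\int cD(s/c)$. In case (i), Jensen's inequality shows that its expectation on prefix $i$ is at least
\[
\frac{c|J_i|\,(c'y_i/c)^{m+1}}{2(m+1)}.
\]
In case (ii), its expectation on the full sequence is at least $\eta N\Lambda$. Since $c'>c$ and $y_N<1$, both bounds exceed the corresponding off-line loss for all $i$ once $m$ is large. This completes the proof of Theorem \ref{thm:band}.

\end{document}
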